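\documentclass[10pt]{article}
\usepackage[margin=1in,letterpaper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\cx}{\preceq}
\newcommand{\Pb}{\overline{\Phi}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\spn}{span}

\title{A Constructive Version of Banaszczyk's Vector Balancing Theorem\\ with the Optimal Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Banaszczyk proved that vectors of $\ell_2$ norm at most $1/5$ can be signed so that their sum lies in any prescribed convex body of Gaussian measure at least $1/2$. We show that $1/5$ can be replaced by $a=\Phi^{-1}(3/4)=0.6744\ldots$, which is best possible. For vectors of norm at most $(1-\eps)a$, we find the signs in expected time polynomial in the input size and $1/\eps$. The body is given by a membership oracle and need not be symmetric.

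The proof rests on two sharp inequalities. The first says that, on vectors of norm at most $1$, the signed sum produced by the Gram--Schmidt walk is dominated in convex order by $\sqrt{\pi/2}\,G$, where $G$ is a standard Gaussian vector. The second says that a finitely supported distribution dominated by $a\sqrt{\pi/2}\,G$ must meet every convex body of Gaussian measure at least $1/2$ whose Gaussian barycenter is the origin. The second inequality also gives a version, with optimal constants, of the equivalence of Dadush, Garg, Lovett and Nikolov between vector balancing and the existence of good coloring distributions.
\end{abstract}

\section{Introduction}

In a vector balancing problem we are given $v_1,\dots,v_n\in\R^m$ and a target set $K\subseteq\R^m$, and we look for a coloring $\chi\in\{-1,1\}^n$ with $\sum_i\chi_iv_i\in K$. Combinatorial discrepancy is the case where the $v_i$ are the columns of an incidence matrix and $K$ is a cube. The basic result for general convex targets is the following.

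\begin{theorem}[Banaszczyk~\cite{Ban98}]\label{thm:bana}
If $v_1,\dots,v_n\in\R^m$ have $\ell_2$ norm at most $1/5$ and $K\subseteq\R^m$ is a convex body of Gaussian measure at least $1/2$, then $\sum_i\chi_iv_i\in K$ for some $\chi\in\{-1,1\}^n$.
\end{theorem}

A halfspace shows that the measure $1/2$ cannot be lowered. There is also a simple limit on the length of the vectors. With $\Phi$ the standard normal distribution function, let
\[
a=\Phi^{-1}(3/4)=0.6744\ldots
\]
The interval $[-a,a]$ has Gaussian measure $1/2$, and it contains neither $v$ nor $-v$ when $|v|>a$. Banaszczyk and Szarek~\cite{BS97} showed that this example is extremal for the weaker problem in which the coefficients may be arbitrary odd integers: every coset of a lattice in $\R^m$ generated by vectors of norm at most $2a$ meets $K$.

Banaszczyk's proof gives no efficient algorithm. Dadush, Garg, Lovett and Nikolov~\cite{DGLN} showed that, for symmetric bodies, Theorem~\ref{thm:bana} is equivalent up to a constant factor to the existence of $O(1)$-subgaussian distributions on signed sums. They reduced asymmetric bodies to symmetric ones by a recentering procedure, and obtained a polynomial time algorithm for vectors of norm $O(1/\sqrt{\log n})$. Bansal, Dadush, Garg and Lovett~\cite{BDGL} then introduced the Gram--Schmidt walk, which samples the required distribution and so handles vectors of norm at most a small constant $c$. Harshaw, S\"avje, Spielman and Zhang~\cite{HSSZ} proved that the walk is $1$-subgaussian, which is optimal. This does not settle the value of $c$, because the passage from subgaussianity to convex bodies uses Talagrand's majorizing measures theorem and loses a further constant.

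Recent work compares signed sums with a standard Gaussian vector $G$ directly. Write $Y\cx Z$, and say that $Y$ is dominated by $Z$ in \emph{convex order}, if $\E f(Y)\le\E f(Z)$ for all convex $f:\R^m\to\R$. Van Handel~\cite{vH25} showed that centered $1$-subgaussian vectors satisfy $Y\cx CG$ for an absolute constant $C$. For vectors of norm at most $1$, a linear time online algorithm of Aden-Ali~\cite{Ade26} writes the signed sum as a sum of three standard Gaussians, which gives $\sum_i\chi_iv_i\cx3G$. Guo, Fang and Lu~\cite{GFL} proved the Koml\'os conjecture, and Ercan~\cite{Erc26} went on to prove the existence of random signs with bounded $\ell_\infty$ discrepancy and $\sum_i\chi_iv_i\cx\sqrt{6.5}\,G$. To our knowledge the optimal constant was not known either for this comparison or for Theorem~\ref{thm:bana}, even non-constructively.

\subsection{Our Results}

We determine both constants, and approach or attain them with efficient algorithms. As in~\cite{DGLN}, we work in the \emph{linear setting}, where the signed sum is measured from an arbitrary shift $t\in\sum_i[-v_i,v_i]$. The case $t=0$ is that of Theorem~\ref{thm:bana}.

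\begin{theorem}[Optimal Constructive Banaszczyk]\label{thm:main}
Let $v_1,\dots,v_n\in\R^m$, let $t\in\sum_{i}[-v_i,v_i]$, and let $K\subseteq\R^m$ be a convex body, not necessarily symmetric, of Gaussian measure at least $1/2$.
\begin{enumerate}
\item If $\max_i\|v_i\|_2\le a$, there is a coloring $\chi\in\{-1,1\}^n$ with $\sum_i\chi_iv_i-t\in K$.
\item If $\max_i\|v_i\|_2\le(1-\eps)a$ with $\eps\in(0,1)$, a randomized algorithm with a membership oracle for $K$ finds such a coloring in expected time polynomial in $m$, $n$ and $1/\eps$.
\end{enumerate}
Both statements fail if $a$ is replaced by a larger number, already for $m=n=1$ and $t=0$.
\end{theorem}

Part 1 strengthens both Theorem~\ref{thm:bana} and the lattice theorem of~\cite{BS97}, and its proof uses neither. The usual passage to the linear setting costs a factor of $2$, whereas here it costs nothing. The algorithm recenters $K$ as in~\cite{DGLN} and then runs the Gram--Schmidt walk. What is new is the analysis, which has two lossless steps. Throughout the paper,
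\[
\sigma=\sqrt{\pi/2}=1.2533\ldots,\qquad \kappa=a\sigma=0.8453\ldots
\]

\subsubsection{The Gram--Schmidt Walk in Convex Order}

\begin{theorem}\label{thm:walk}
Let $v_1,\dots,v_n\in\R^m$ have $\ell_2$ norm at most $1$, and let $\chi\in\{-1,1\}^n$ be the output of the Gram--Schmidt walk started at $x\in[-1,1]^n$. Then
\[
\sum_{i=1}^n(\chi_i-x_i)v_i\ \cx\ \sqrt{\pi/2}\;G .
\]
\end{theorem}

No distribution on colorings does better in general. Indeed, take a single unit vector in $\R$ and $x=0$; then $|\chi_1|=1=\sigma\E|G|$. For one-dimensional projections, Theorem~\ref{thm:walk} follows from~\cite{HSSZ} and a sharp scalar comparison of Zhang~\cite{Zha26}. The constant $\sigma$ also appears in Ercan's results on unconstrained integer rounding~\cite{Erc26}.

We prove the theorem by writing the signed sum as a conditional expectation of $\sigma G$. The walk works on one pivot coordinate at a time. The difficulty is that, while the pivot moves, other coordinates freeze and the direction of motion changes in a way that depends on the pivot's path. We attach to each pivot a Brownian motion conditioned to end with the pivot's final sign, and read the coordinates of $G$ off its innovation process. The key inequality is that this process reveals the sign at rate at least $1/\sigma$, whatever the walk has revealed about the sign so far.

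\subsubsection{From Convex Order to Convex Bodies}

Convex order controls means, while the hypothesis on $K$ concerns a median. The next theorem converts one into the other.

\begin{theorem}\label{thm:hit}
Let $K\subseteq\R^m$ be a convex body of Gaussian measure at least $1/2$ that contains the ball $aB_2^m$. Let $\eps\in[0,1]$, and let $Y$ be a finitely supported random vector with $Y\cx(1-\eps)\kappa G$. Then $\Pr[Y\in K]$ is positive, and is at least $\eps^2/3$.
\end{theorem}

The ball is automatically contained in $K$ when the Gaussian barycenter of $K$ is the origin (Lemma~\ref{lem:ball}). In particular, Theorems~\ref{thm:walk} and~\ref{thm:hit} give a \emph{universal} sampler for symmetric bodies. On vectors of norm at most $(1-\eps)a$, one run of the walk, which never looks at $K$, succeeds with probability at least $\eps^2/3$.

The natural way to prove Theorem~\ref{thm:hit} would be to bound the expected gauge $\E\|G\|_K$, but this loses a constant. We instead enclose $K$ in a polyhedron and optimize a separate weight for each facet. Either the weights give a convex function that certifies the conclusion, or space splits into convex cells, one per facet, whose barycenters lie far out. We exclude the second case by an inequality between the mean and a quantile of a strongly log-concave variable.

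Theorem~\ref{thm:hit} also gives a sharp form of the main equivalence of~\cite{DGLN}, with convex order in place of subgaussianity. For a finite set $T\subseteq\R^m$, let $s_b(T)$ be the infimum of the $s>0$ such that $T$ meets $sK$ for every symmetric convex body $K$ of Gaussian measure at least $1/2$. Let $s_c(T)$ be the infimum of the $s>0$ such that $T$ supports a random vector $Y\cx sG$.

\begin{corollary}[Sharp Equivalence]\label{cor:equiv}
Every nonempty finite set $T=-T$ satisfies $s_c(T)\le s_b(T)\le s_c(T)/\kappa$. Neither constant can be improved.
\end{corollary}

The new part is the upper bound on $s_b$. The lower bound is the symmetric version of a result of Ercan~\cite{Erc26}, which refines the minimax argument of~\cite{DGLN}.

\subsubsection{Other Values of the Gaussian Measure}

\begin{corollary}\label{cor:range}
For $p\in(0,1)$, consider the largest $c$ such that, in every dimension, vectors of norm at most $c$ can be signed into every convex body of Gaussian measure at least $p$.
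\begin{enumerate}
\item If $p\le1/2$ and only symmetric bodies are allowed, then $c=\Phi^{-1}((1+p)/2)$.
\item If $p\ge1-1/e$, then $c=\sqrt{2/\pi}$.
\end{enumerate}
\end{corollary}

Part 1 follows from Theorem~\ref{thm:main} and the $S$-inequality~\cite{LO99}. This use of the $S$-inequality is known; see Szusterman~\cite{Szu24}.

\paragraph*{Conclusion and Open Problems}
The optimal constant in Banaszczyk's theorem is the one forced by an interval, and every smaller constant is achievable in polynomial time. We leave three questions open. The first is whether the slack $\eps$ in the algorithm can be removed. The second is whether Theorem~\ref{thm:hit} holds, for $\eps=0$, without the ball assumption; the recentering would then be unnecessary for existence. The third is the value of $c$ in Corollary~\ref{cor:range} for $1/2<p<1-1/e$, where the two extremal examples give $c\le\min\{\Phi^{-1}((1+p)/2),\sqrt{2/\pi}\}$.

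\paragraph*{Organization}
Section~\ref{sec:prelims} collects notation and the results we quote. Section~\ref{sec:walk} proves Theorem~\ref{thm:walk}, and Section~\ref{sec:hit} proves Theorem~\ref{thm:hit}. Section~\ref{sec:main} combines them to prove Theorem~\ref{thm:main} and the two corollaries. The one-dimensional estimate used in Section~\ref{sec:hit} is proved in Section~\ref{sec:quantile}.

\section{Preliminaries}\label{sec:prelims}

\paragraph*{Basic Concepts}
A convex body is a closed convex set with nonempty interior; it may be unbounded. We write $B_2^m$ for the Euclidean unit ball and $V$ for the matrix with columns $v_1,\dots,v_n$. If $Y$ is a conditional expectation of $Z$, then $Y\cx Z$ by Jensen's inequality. For convex $f$ and $\eps\in[0,1]$ we have
\begin{equation}\label{eq:shrink}
\E f((1-\eps)G)\le(1-\eps)\E f(G)+\eps f(0)\le\E f(G),
\end{equation}
so $sG\cx s'G$ whenever $0\le s\le s'$.

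\paragraph*{Gaussian measure}
We write $\gamma$ for the standard Gaussian measure on the ambient space, and $\gamma_W$ for the one on a subspace $W$. The barycenter of a convex body is $b(K)=\E[G\mid G\in K]$; for a body inside $W$ it is taken with respect to $\gamma_W$. Let $\varphi$ be the standard normal density, $\Pb=1-\Phi$, and $H=\varphi/\Pb$. For a standard normal $g$,
\[
H(k)=\E[g\mid g>k],\qquad 1-H'(k)=\operatorname{Var}(g\mid g>k)\in(0,1).
\]
Thus $H$ is an increasing $1$-Lipschitz bijection from $\R$ to $(0,\infty)$, and $H(0)=1/\sigma$.

A real random variable is \emph{strongly log-concave} if its density is $\varphi$ times a log-concave function. This class is closed under translation. If $C$ is convex with $\gamma(C)>0$ and $\theta$ is a unit vector, then $\pr{\theta}{G}$ conditioned on $G\in C$ is strongly log-concave, by Pr\'ekopa's theorem~\cite{Pre73}.

\begin{lemma}\label{lem:ball}
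If $K$ is a convex body with $\gamma(K)\ge1/2$ and $\|b(K)\|_2\le\delta\le a/3$, then $(a-3\delta)B_2^m\subseteq K$.
\end{lemma}
\begin{proof}
Suppose $K\subseteq\{y:\pr{\theta}{y}\le h\}$, where $\theta$ is a unit vector and $h<a$. It suffices to show that $h\ge a-3\delta$. Since $\gamma(K)\ge1/2$, we have $h\ge0$. With $g=\pr{\theta}{G}$, the inequality $(g+a)\one_{G\in K}\le(g+a)\one_{-a\le g\le h}$ holds pointwise. Taking expectations,
\[
\frac{a-\delta}{2}\le\gamma(K)\big(a+\pr{\theta}{b(K)}\big)\le\frac a2-\int_h^a(u+a)\varphi(u)\,du\le\frac a2-(a-h)\,a\varphi(a).
\]
The claim follows because $a\varphi(a)>1/6$.
\end{proof}

\paragraph*{Recentering}
Fix $v_1,\dots,v_n$, $t$ and $K$ as in Theorem~\ref{thm:main}. For $x\in[-1,1]^n$, put
\[
A_x=\{i:|x_i|<1\},\qquad W_x=\spn(v_i:i\in A_x),\qquad K_x=\big(K-(Vx-t)\big)\cap W_x .
\]
If a coloring $\chi$ agrees with $x$ outside $A_x$, then $V\chi-t\in K$ if and only if $V(\chi-x)\in K_x$.

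\begin{theorem}[Dadush, Garg, Lovett, Nikolov~\cite{DGLN}]\label{thm:recenter}
There is an $x\in[-1,1]^n$ with $\gamma_{W_x}(K_x)\ge1/2$ and $b(K_x)=0$. Moreover, given $\delta>0$ and a membership oracle for $K$, a randomized algorithm running in time polynomial in $m$, $n$ and $1/\delta$ outputs, with probability at least $1/2$, an $x$ with $\gamma_{W_x}(K_x)\ge1/2$ and $\|b(K_x)\|_2\le\delta$. When $W_x=\{0\}$, these conclusions mean that $Vx-t\in K$.
\end{theorem}

In the first arXiv version of~\cite{DGLN}, this is Theorem~6 and the theorem of Section~6, together with the reduction to linearly independent vectors in Section~2. It places no restriction on the lengths of the vectors.

\paragraph*{Computational Model}
We use the model of~\cite{DGLN}. Running time counts membership queries and operations on real numbers, and the algorithm may draw uniform and Gaussian random variables.

\section{The Gram--Schmidt Walk in Convex Order}\label{sec:walk}

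In this section we prove Theorem~\ref{thm:walk}. We first recall the walk of~\cite{BDGL}. It starts at $x(0)=x$. For $r=1,2,\dots$, as long as the set $A_r=\{i:|x(r-1)_i|<1\}$ is nonempty, step $r$ does the following.
\begin{enumerate}
\item Let the \emph{pivot} be $p_r=\max A_r$, and let $L_r=\spn(v_i:i\in A_r\setminus\{p_r\})$.
\item By a fixed deterministic rule, choose $u(r)\in\R^n$ supported on $A_r$, with $u(r)_{p_r}=1$, such that $Vu(r)$ is the orthogonal projection of $v_{p_r}$ onto $L_r^\perp$.
\item Let $[-\delta^-,\delta^+]$ be the set of $\delta$ for which $x(r-1)+\delta u(r)\in[-1,1]^n$. Choose $\delta_r\in\{-\delta^-,\delta^+\}$ at random with mean zero, and set $x(r)=x(r-1)+\delta_ru(r)$.
\end{enumerate}
Each step sends at least one more coordinate to $\pm1$, so the walk reaches a coloring $\chi$ within $n$ steps. The sequence $x(r)$ is a martingale. The steps that share a pivot are consecutive; they form a \emph{phase}, which ends when the pivot reaches $\pm1$.

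The following orthogonal decomposition underlies the analyses in~\cite{BDGL,HSSZ}.

\begin{lemma}\label{lem:decomp}
There are pairwise orthogonal vectors $z_r$, one for each step, such that $z_r$ is determined by the first $r-1$ steps, $\sum_{r:p_r=i}\|z_r\|_2^2\le\|v_i\|_2^2$ for each $i$, and
\[
V(\chi-x)=\sum_r\big(\chi_{p_r}-x(r-1)_{p_r}\big)z_r .
\]
\end{lemma}
\begin{proof}
Put $L_0=\R^m$. The sets $A_r\setminus\{p_r\}$ decrease with $r$, so $L_0\supseteq L_1\supseteq\cdots$. Let $z_r$ be the orthogonal projection of $v_{p_r}$ onto $L_{r-1}\cap L_r^\perp$. These subspaces are pairwise orthogonal and are determined before step $r$, which gives the first three claims.

Consider a phase with pivot $p$ and steps $r_0,\dots,r_1$. Since $v_p\in L_{r_0-1}$, we have $Vu(r)=z_{r_0}+\dots+z_r$ during the phase. The phase therefore contributes
\[
\sum_{r=r_0}^{r_1}\delta_rVu(r)=\sum_{r=r_0}^{r_1}(\delta_r+\dots+\delta_{r_1})z_r=\sum_{r=r_0}^{r_1}\big(\chi_p-x(r-1)_p\big)z_r
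\]
to $V(\chi-x)$. Summing over the phases finishes the proof.
\end{proof}

Let $Q$ be Wiener measure on $C[0,1]$, with coordinate process $B$ and natural filtration $(\mathcal F_s)$. For $\mu\in[-1,1]$, let $Q_\mu$ have density $1+\mu\sign(B_1)$ with respect to $Q$. Then $Q_{1}$ and $Q_{-1}$ are the laws of Brownian motion conditioned on the sign of its endpoint, and
\begin{equation}\label{eq:mix}
Q_\mu=\tfrac{1+\mu}{2}\,Q_1+\tfrac{1-\mu}{2}\,Q_{-1}.
\end{equation}
The process in the next lemma is the innovation process of filtering theory~\cite{FKK72}. The point is that the bound on $\rho$ holds for every $\mu$.

\begin{lemma}\label{lem:innov}
For each $\mu\in(-1,1)$ there is an adapted process $W^\mu$ that is an $(\mathcal F_s)$-Brownian motion under $Q_\mu$ and has the following property. For all $0\le s<\tau\le1$ there is a number $\rho=\rho(\mu,s,\tau)\ge1/\sigma$ such that
\[
\E_{Q_\eta}\big[W^\mu_\tau-W^\mu_s\big]=\rho\,(\tau-s)(\eta-\mu)\qquad\text{for }\eta\in\{-1,1\}.
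\]
\end{lemma}
\begin{proof}
Let $N_u=\E_Q[\sign(B_1)\mid\mathcal F_u]$, which equals $2\Phi(B_u/\sqrt{1-u})-1$ for $u<1$. By It\^o's formula,
\[
N_s=\int_0^sk_u\,dB_u,\qquad k_u=\frac{2}{\sqrt{1-u}}\,\varphi\Big(\frac{B_u}{\sqrt{1-u}}\Big).
\]
The convolution of the $N(0,u)$ and $N(0,1-u)$ densities is $\varphi$, so $\E_Qk_u=2\varphi(0)=1/\sigma$. The reflection $B\mapsto-B$ preserves $k_u$ and negates $N_u$, so $\E_Q[k_uN_u]=0$.

The density of $Q_\mu$ on $\mathcal F_u$ is $1+\mu N_u\in[1-|\mu|,1+|\mu|]$. By Girsanov's theorem,
\[
W^\mu_s=B_s-\int_0^s\frac{\mu k_u}{1+\mu N_u}\,du
\]
is an $(\mathcal F_s)$-Brownian motion under $Q_\mu$. The It\^o isometry gives $\E_{Q_\eta}[B_\tau-B_s]=\eta\int_s^\tau\E_Qk_u\,du$, and the density of $Q_\eta$ on $\mathcal F_u$ is $1+\eta N_u$. Hence
\[
\E_{Q_\eta}\big[W^\mu_\tau-W^\mu_s\big]
=\int_s^\tau\E_Q\Big[\eta k_u-\frac{(1+\eta N_u)\mu k_u}{1+\mu N_u}\Big]du
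=(\eta-\mu)\int_s^\tau\E_Q\Big[\frac{k_u}{1+\mu N_u}\Big]du .
\]
Since $1/(1+y)\ge1-y$ for $y>-1$, the last integrand is at least $\E_Q[k_u(1-\mu N_u)]=1/\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
Let $\mathcal H$ be the $\sigma$-field generated by the whole run of the walk. We construct a standard Gaussian vector $G$ with $\sigma\E[G\mid\mathcal H]=V(\chi-x)$.

Given $\mathcal H$, draw independent paths $B^1,\dots,B^n$, where $B^i$ has law $Q_{\chi_i}$. Independently of everything else, draw standard normals $\zeta_1,\dots,\zeta_n$ and a standard Gaussian vector $G'\in\R^m$. If the walk stops before step $r\le n$, or if $z_r=0$, put $w_r=0$ and $g_r=\zeta_r$. Otherwise let
\[
p=p_r,\qquad \mu=x(r-1)_p,\qquad s=\sum_{r'<r:\ p_{r'}=p}\|z_{r'}\|_2^2,\qquad \tau=s+\|z_r\|_2^2 .
\]
By Lemma~\ref{lem:decomp}, these are determined by the first $r-1$ steps, and $\tau\le1$. With $\omega=1/(\sigma\rho(\mu,s,\tau))\in(0,1]$, put
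\[
w_r=\frac{z_r}{\|z_r\|_2},\qquad
g_r=\omega\,\frac{W^\mu_\tau(B^p)-W^\mu_s(B^p)}{\|z_r\|_2}+\sqrt{1-\omega^2}\,\zeta_r .
\]
Let $\Pi$ be the orthogonal projection onto $\spn(w_1,\dots,w_n)^\perp$, and define
\[
G=\sum_{r=1}^ng_rw_r+\Pi G'.
\]
Lemma~\ref{lem:innov} gives $\sigma\E[g_rw_r\mid\mathcal H]=(\chi_p-\mu)z_r$. By Lemma~\ref{lem:decomp}, $\sigma\E[G\mid\mathcal H]=V(\chi-x)$. It remains to check that $G$ is standard Gaussian.

\begin{claim}\label{cl:normal}
Conditioned on the first $r-1$ steps of the walk and on $g_1,\dots,g_{r-1}$, the variable $g_r$ is standard normal.
\end{claim}

To prove the claim, fix the first $r-1$ steps. We may assume that $w_r\ne0$. The conditioning fixes $p,\mu,s,\tau$, and also the final colors of the pivots of all earlier phases. Since the walk is a martingale, $\chi_p=1$ with conditional probability $(1+\mu)/2$. By~\eqref{eq:mix}, the path $B^p$ has conditional law $Q_\mu$, and it is conditionally independent of the paths of the earlier pivots and of the $\zeta$'s. The variables $g_1,\dots,g_{r-1}$ are functions of those earlier paths, of $\zeta_1,\dots,\zeta_{r-1}$, and of $B^p$ restricted to $[0,s]$. Under $Q_\mu$, the increment $W^\mu_\tau-W^\mu_s$ is $N(0,\|z_r\|_2^2)$ and independent of $\mathcal F_s$. The claim follows.

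Now fix $\theta\in\R^m$, and let
\[
M_r=\prod_{j\le r}\exp\Big(\mathrm{i}\,g_j\pr{\theta}{w_j}+\tfrac12\pr{\theta}{w_j}^2\Big).
\]
These variables are bounded, and $w_1,\dots,w_r$ are determined by the first $r-1$ steps. Claim~\ref{cl:normal} therefore gives $\E M_r=\E M_{r-1}$, so $\E M_n=1$. We integrate out $G'$ and use $\|\Pi\theta\|_2^2=\|\theta\|_2^2-\sum_j\pr{\theta}{w_j}^2$ to get
\[
\E e^{\mathrm{i}\pr{\theta}{G}}=e^{-\|\theta\|_2^2/2}\,\E M_n=e^{-\|\theta\|_2^2/2}.
\]
Thus $G$ is standard Gaussian, and the theorem follows from Jensen's inequality.
\end{proof}

\section{Convex Order and Convex Bodies}\label{sec:hit}

In this section we prove Theorem~\ref{thm:hit}. The proof compares the mean of a strongly log-concave variable with one of its quantiles. For a sharp result, the half-normal distribution must be extremal in this comparison. That fails narrowly for the median, but holds for a nearby quantile, which we now define. Let
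\begin{equation}\label{eq:constants}
a_*=H^{-1}(\sigma),\qquad q=2\Pb(a_*),\qquad D=1/\sigma-a_* .
\end{equation}
Since $H(0.6)=1.21\ldots<\sigma<1.27\ldots=H(a)$, we have $0.6<a_*<a$. Consequently
\begin{equation}\label{eq:numerics}
1/2<q<1,\qquad 0<D<0.2,\qquad a-a_*<0.08 .
\end{equation}
We defer the proof of the following estimate to Section~\ref{sec:quantile}. It is an equality for $X=|g|$.

\begin{theorem}\label{thm:quantile}
Every strongly log-concave random variable $X$ satisfies $\Pr[X\ge\E X-D]\ge q$.
\end{theorem}

Fix distinct unit vectors $\theta_1,\dots,\theta_N\in\R^m$. For $h\in\R^N$ and $\lambda\in[0,\infty)^N$, write
\[
P(h)=\{y:\pr{\theta_j}{y}\le h_j\text{ for all }j\},\qquad
F_\lambda(y)=\max_{j}\lambda_j\big(\pr{\theta_j}{y}-h_j\big).
\]
If all $\lambda_j$ are positive, then $P(h)=\{F_\lambda\le0\}$.

\begin{lemma}\label{lem:cells}
For every $h\in\R^N$ and $s>0$, at least one of the following holds.
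\begin{enumerate}
\item There is a $\lambda\in(0,\infty)^N$ with $\E F_\lambda(sG)\le0$.
\item Up to null sets, $\R^m$ is partitioned into convex sets $C_1,\dots,C_N$ of positive measure such that $\E[\pr{\theta_j}{G}\mid G\in C_j]>h_j/s$ for all $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose the first alternative fails, and let $\Lambda(\lambda)=\E F_\lambda(sG)$. If $\lambda\ne0$ has a zero entry, then $F_\lambda$ is nonnegative and is positive on an open set. So $\Lambda(\lambda)>0$ for every nonzero $\lambda\in[0,\infty)^N$. By continuity and homogeneity, $\Lambda(\lambda)\ge c\sum_j\lambda_j$ for some $c>0$. It follows that $\Lambda(\lambda)-\sum_j\log\lambda_j$ attains its minimum at some $\lambda\in(0,\infty)^N$.

Let $C_j$ be the convex set of points $y$ at which index $j$ attains the maximum defining $F_\lambda(sy)$. The affine functions in that maximum have distinct gradients, so ties form a null set. By dominated convergence, $\Lambda$ is differentiable at $\lambda$, and the first order condition reads
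\[
\E\big[(s\pr{\theta_j}{G}-h_j)\one_{G\in C_j}\big]=1/\lambda_j>0\qquad\text{for all }j.
\]
This is the second alternative.
\end{proof}

The next lemma lets us pass from the quantile $q$ back to $1/2$. It integrates along the outer normals of the facets, an idea used by Nazarov~\cite{Naz03} to bound Gaussian perimeters.

\begin{lemma}\label{lem:facets}
Let $h,h'\in\R^N$ and $c\ge1$ satisfy $\Pb(h'_j)\le c\,\Pb(h_j)$ for all $j$. Then
\[
\Pr[G\notin P(h')]\le c\Pr[G\notin P(h)].
\]
\end{lemma}
\begin{proof}
Let $R_j$ be the set of points $y$ at which $j$ maximizes $\pr{\theta_j}{y}-h'_j$. These sets partition $\R^m$ up to null sets, and a point of $R_j$ lies outside $P(h')$ exactly when $\pr{\theta_j}{y}>h'_j$. Since $\pr{\theta_i}{\theta_j}\le1$ for all $i$, the set $R_j$ is closed under adding positive multiples of $\theta_j$. So it meets each line parallel to $\theta_j$ in a set of the form $\{\pr{\theta_j}{y}\ge k\}$, with $k\in[-\infty,\infty]$.

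On such a line, the part of $R_j$ outside $P(h')$ has one-dimensional Gaussian measure $\Pb(\max\{k,h'_j\})$. The part outside $P(h)$ has measure at least $\Pb(\max\{k,h_j\})$. Considering the cases $k\ge h_j$ and $k<h_j$ shows that the first quantity is at most $c$ times the second. Integrate over the lines and sum over $j$.
\end{proof}

\begin{proposition}\label{prop:weights}
If $h_j\ge a$ for all $j$ and $\gamma(P(h))\ge1/2$, then $\E F_\lambda(\kappa G)\le0$ for some $\lambda\in(0,\infty)^N$.
\end{proposition}
\begin{proof}
Otherwise, Lemma~\ref{lem:cells} gives convex cells $C_j$ with $\beta_j:=\E[\pr{\theta_j}{G}\mid G\in C_j]>h_j/\kappa$. Put $h'_j=\beta_j-D$. Applying Theorem~\ref{thm:quantile} in each cell,
\begin{equation}\label{eq:lower}
\Pr[G\notin P(h')]\ge\sum_j\gamma(C_j)\Pr\big[\pr{\theta_j}{G}>h'_j\bigm|G\in C_j\big]\ge q .
\end{equation}

We next show that $\psi(u)=\Pb(u/\kappa-D)/\Pb(u)$ is decreasing on $[a,\infty)$. Since $a/\kappa-D=a_*$ and $\kappa<1$, \eqref{eq:numerics} gives $u/\kappa-D\ge u-0.08$ on this interval. As $H$ is increasing and $1$-Lipschitz,
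\[
H(u/\kappa-D)\ge H(u)-0.08>\kappa H(u),
\]
where the last step uses $(1-\kappa)H(u)\ge(1-\kappa)H(a)>0.15$. Hence $(\log\psi)'(u)=H(u)-H(u/\kappa-D)/\kappa<0$.

Now $\psi(a)=4\Pb(a_*)=2q$, so $\Pb(h'_j)/\Pb(h_j)<\psi(h_j)\le2q$ for all $j$. Because $2q>1$, Lemma~\ref{lem:facets} applies with some $c<2q$. It gives $\Pr[G\notin P(h')]\le c/2<q$, contradicting~\eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hit}]
We may assume that some value of $Y$ lies outside $K$. Separate each such value strictly from $K$ by a unit vector. Let $\theta_1,\dots,\theta_N$ be the distinct vectors obtained, and let $h_j=\sup_{y\in K}\pr{\theta_j}{y}\ge a$. Then $K\subseteq P(h)$, and $Y\in K$ if and only if $Y\in P(h)$. Let $F=F_\lambda$ be given by Proposition~\ref{prop:weights}. The event $\mathcal E=\{Y\in K\}$ is then the event $\{F(Y)\le0\}$. By~\eqref{eq:shrink},
\[
\E F(Y)\le\E F((1-\eps)\kappa G)\le\eps F(0)\le0,
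\]
so $\Pr[\mathcal E]>0$.

For the quantitative bound, choose $j$ with $F(0)=-\lambda_jh_j$. Then $-F(y)\le|F(0)|\,(1-\pr{\theta_j}{y}/h_j)$ for all $y$. Convex order gives $\E Y=0$ and $\E\pr{\theta_j}{Y}^2\le\kappa^2$. By Cauchy--Schwarz,
\[
\eps\le\frac{\E[-F(Y)\one_{\mathcal E}]}{|F(0)|}\le\E\Big[\Big(1-\frac{\pr{\theta_j}{Y}}{h_j}\Big)\one_{\mathcal E}\Big]\le\sqrt{(1+\kappa^2/a^2)\Pr[\mathcal E]} .
\]
Finally, $1+\kappa^2/a^2=1+\pi/2<3$.
\end{proof}

\section{Optimal Vector Balancing}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For part 1, take $x$ from the first statement of Theorem~\ref{thm:recenter}. If $W_x=\{0\}$, any coloring that agrees with $x$ outside $A_x$ works. Otherwise we work inside $W_x$. Run the Gram--Schmidt walk from $x$; it moves only the coordinates in $A_x$. By Theorem~\ref{thm:walk} and scaling, $Y=V(\chi-x)$ satisfies $Y\cx a\sigma G=\kappa G$, where $G$ is standard Gaussian on $W_x$. By Lemma~\ref{lem:ball}, $K_x$ contains the ball of radius $a$ in $W_x$. Theorem~\ref{thm:hit} with $\eps=0$ shows that $Y\in K_x$, and hence $V\chi-t\in K$, with positive probability.

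For part 2, the algorithm repeats the following trial until it succeeds.
\begin{enumerate}
\item Run the algorithm of Theorem~\ref{thm:recenter} with $\delta=a\eps/6$ to get $x$. If it reports failure, end the trial.
\item Run the Gram--Schmidt walk from $x$ to get $\chi$.
\item Ask the oracle whether $V\chi-t\in K$, and return $\chi$ if so.
\end{enumerate}
The output is always correct, and each trial takes polynomial time. Condition on the first step succeeding, which has probability at least $1/2$. As before, we may assume that $W_x\ne\{0\}$. By Lemma~\ref{lem:ball}, the body $K'=K_x/(1-\eps/2)$ contains the ball of radius $a$ in $W_x$. It also contains $K_x$, so it has measure at least $1/2$. By Theorem~\ref{thm:walk},
\[
\frac{V(\chi-x)}{1-\eps/2}\ \cx\ \frac{1-\eps}{1-\eps/2}\,\kappa G\ \cx\ (1-\eps/2)\kappa G .
\]
Theorem~\ref{thm:hit}, applied to $K'$, gives $V(\chi-x)\in K_x$ with probability at least $\eps^2/12$. So the expected number of trials is at most $24/\eps^2$.

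The example $K=[-a,a]\subseteq\R$, with one vector of length greater than $a$, shows optimality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
Let $Y\cx sG$ be supported on $T$, and let $K$ be symmetric with $\gamma(K)\ge1/2$. By Lemma~\ref{lem:ball} and Theorem~\ref{thm:hit}, the vector $\kappa Y/s$ takes some value in $K$. Thus $s_b(T)\le s_c(T)/\kappa$. For $T=\{-1,1\}\subseteq\R$ we have $s_b(T)=1/a$ and $s_c(T)\le\sigma$, so equality holds.

For the other inequality, let $s>s_b(T)$ and let $f$ be convex and Lipschitz. Kwapie\'n~\cite{Kwa94} proved that the median of a convex function of $G$ is at most its mean. Hence the symmetric convex set $\{y:f(sy)+f(-sy)\le2\E f(sG)\}$ has measure at least $1/2$. Since $T=-T$, some $y\in T$ has $f(y)\le\E f(sG)$. As $f$ varies, the vectors $(f(y)-\E f(sG))_{y\in T}$ therefore form a convex cone that misses the open positive orthant. A separating hyperplane gives a distribution on $T$ with $\E f(Y)\le\E f(sG)$ for all such $f$. Monotone approximation extends this to all convex $f$, so $s_c(T)\le s$.

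To see that this is sharp, let $T$ be a symmetric $\delta$-net of the unit sphere in $\R^m$. Second moments give $s_c(T)\ge1/\sqrt m$. A symmetric convex body of measure at least $1/2$ contains $aB_2^m$, and also a point whose norm is the median $M_m$ of $\|G\|_2$. Hence $s_b(T)\le1/M_m+\delta/a$. Now let $\delta\to0$ and use $M_m/\sqrt m\to1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:range}]
For part 1, put $a_p=\Phi^{-1}((1+p)/2)\le a$. The $S$-inequality~\cite{LO99} states that a symmetric convex set with $\gamma(K)\ge\Pr[|g|\le w]$ satisfies $\gamma(sK)\ge\Pr[|g|\le sw]$ for all $s\ge1$. So $(a/a_p)K$ has measure at least $1/2$, and Theorem~\ref{thm:main} applies to this body and the vectors $(a/a_p)v_i$. The interval $[-a_p,a_p]$ shows optimality.

For part 2, let the vectors have norm at most $1/\sigma$. By Theorem~\ref{thm:walk}, the walk started at $0$ gives $Y=V\chi\cx G$. Suppose that $Y$ never lies in $K$. As in the proof of Theorem~\ref{thm:hit}, there is a polyhedron $P(h)\supseteq K$ that contains no value of $Y$. Then $\E F_\lambda(G)\ge\E F_\lambda(Y)>0$ for all positive $\lambda$, so the second alternative of Lemma~\ref{lem:cells} holds with $s=1$. A log-concave variable is at least its mean with probability at least $1/e$~\cite{LV07}, and its density is positive near its mean. Thus $\Pr[\pr{\theta_j}{G}>h_j\mid G\in C_j]>1/e$ for all $j$. This gives $\gamma(K)<1-1/e$, a contradiction.

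For optimality, let $\sqrt{2/\pi}<c'<c$ and $v_i=ce_i$ for $i\le m$. The body $\{y:\|y\|_1\le c'm\}$ contains no signed sum, and its measure tends to $1$ by the law of large numbers.
\end{proof}

\section{An Estimate on Quantiles of Strongly Log-Concave Variables}\label{sec:quantile}

In this section we prove Theorem~\ref{thm:quantile}, with the constants defined in~\eqref{eq:constants}. We first prove it for a standard normal conditioned on $g>k$, and then reduce the general case to that one.

\begin{lemma}\label{lem:trunc}
For all $k\in\R$, we have $\Pb(H(k)-D)\ge q\,\Pb(k)$.
\end{lemma}
\begin{proof}
Let $r=H-k>0$ and $\nu=1-Hr\in(0,1)$, viewed as functions of $k$. They are the mean and the variance of $g-k$ conditioned on $g>k$. For $k>0$, this conditioned variable is stochastically dominated by an exponential of rate $k$, so $r$ and $\nu$ tend to $0$ as $k\to\infty$. Differentiation gives
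\[
H'=Hr=1-\nu,\qquad r'=-\nu,\qquad \nu'=-H(r^2-\nu).
\]

\paragraph*{Step 1: $r^2>\nu+\nu^2$.}
Let $Z=r^2-\nu-\nu^2$, so that $Z'=-2r\nu+H(r^2-\nu)(1+2\nu)$. We claim that $Z'<0$ wherever $Z\le0$. This is clear if $r^2\le\nu$. If $\nu<r^2\le\nu+\nu^2$, we substitute $H=(1-\nu)/r$ to get
\[
Z'\le\frac{\nu}{r}\big(\nu(1-\nu)(1+2\nu)-2r^2\big)<\frac{\nu^2}{r}\big((1-\nu)(1+2\nu)-2\big)<0 .
\]
So if $Z\le0$ at some point, then $Z$ strictly decreases from there on. This is impossible, since $Z\to0$ as $k\to\infty$.

\paragraph*{Step 2: $R=\nu^2/(Hr^2)$ is strictly decreasing.}
By Step 1, $\nu'<-H\nu^2$ and $r^2>2\nu^2$. Hence
\[
(\log R)'=\frac{2\nu'}{\nu}-r+\frac{2\nu}{r}<-\frac{2\nu(1-\nu)}{r}-r+\frac{2\nu}{r}=\frac{2\nu^2-r^2}{r}<0 .
\]
We also note that $R(0)=(1-2/\pi)^2/(2/\pi)^{3/2}>0.25>D$.

\paragraph*{Step 3: Locating the minimum.}
Put $\xi=H(k)-D$ and $\Psi(k)=\log\Pb(\xi)-\log\Pb(k)$. At $k=0$ we have $\xi=a_*$, so $\Psi(0)=\log q<0$. We must show that $\Psi\ge\Psi(0)$. We compute
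\[
\Psi'=H\cdot(1-S),\qquad\text{where }S=r\,H(\xi).
\]
By the choice of $a_*$, we have $S(0)=H(a_*)/\sigma=1$, so $0$ is a critical point. At any critical point, $H(\xi)=1/r$, and so
\[
\frac{H'(\xi)}{H(\xi)}=H(\xi)-\xi=\frac1r-H(k)+D=\frac\nu r+D .
\]
At such a point, therefore,
\[
S'=(\log S)'=-\frac\nu r+\Big(\frac\nu r+D\Big)(1-\nu)=(1-\nu)(D-R),
\]
and $\Psi''=H(1-\nu)(R-D)$ has the sign of $R-D$.

By Step 2, the set $\{R>D\}$ is an interval $(-\infty,k_1)$ with $0<k_1\le\infty$. Every critical point in it is a strict local minimum. Hence $0$ is the only one, and $\Psi\ge\Psi(0)$ on the closure of this interval. Suppose now that $\Psi<\Psi(0)$ at some point beyond $k_1$. For large $k$ we have $r\le D$, so $\xi\le k$ and $\Psi(k)\ge0$. Thus $\Psi$ attains its minimum over $[k_1,\infty)$ at an interior point. There $R<D$, so $\Psi''<0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quantile}]
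After a translation, we may assume that $\Pr[X\ge0]=q$. We must then show that $\E X\le D$. Let $f$ be the density of $X$. The point $0$ is interior to its support, so $f(0)>0$. Choose $y$ with $qH(y)=f(0)$, and let
\[
f_1(u)=q\,\varphi(u+y)/\Pb(y).
\]
Then $f_1(0)=f(0)$ and $\int_0^\infty f_1=q=\int_0^\infty f$.

The function $\log(f/f_1)$ is concave and vanishes at $0$. By the equality of the two integrals, it is nonnegative at some positive point. Concavity now gives two facts. First, $f\le f_1$ on $(-\infty,0)$. Second, on $(0,\infty)$ the difference $f-f_1$ changes sign at most once, from positive to negative.

By the first fact, $\int_{-\infty}^0f_1\ge1-q$. So there is a $k\in[-\infty,y)$ for which $f_2=f_1\one_{(k-y,\infty)}$ is a probability density. This means that $\Pb(y)=q\,\Pb(k)$, and that $f_2$ is the density of $g-y$ conditioned on $g>k$. On each of the half-lines $(-\infty,0)$ and $(0,\infty)$, the difference $f-f_2$ has integral zero, and is first nonnegative and then nonpositive. Hence $\int u\,(f-f_2)(u)\,du\le0$, that is,
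\[
\E X\le H(k)-y ,
\]
where $H(-\infty)=0$. Lemma~\ref{lem:trunc} extends to $k=-\infty$ by continuity, and gives $\Pb(H(k)-D)\ge q\,\Pb(k)=\Pb(y)$. Thus $H(k)-y\le D$, as required.
\end{proof}

\end{document}
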